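\documentclass[reqno,11pt]{amsart}

\usepackage{amsmath,amsfonts,amssymb,amsthm}

\def\R{\mathbb R}
\def\X{\mathcal X}
\def\LL{\mathcal L}
\def\QQ{\mathcal Q}
\def\div{\operatorname{div}}
\def\curl{\operatorname{curl}}
\def\tr{\operatorname{tr}}
\def\conv{\operatorname{conv}}
\def\op{\mathrm{op}}
\def\dx{\,dx}
\def\bD{\mathbf D}
\def\bB{\mathbf B}
\def\bE{\mathbf E}
\def\bH{\mathbf H}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Static Born--Infeld equations]{The static Born--Infeld equations with electric and magnetic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the nonconvex Born--Infeld energy
\begin{equation*}
\int_{\R^3}\sqrt{1+|\bD|^2+|\bB|^2+|\bD\times\bB|^2}-1\dx
\end{equation*}
among fields with prescribed electric and magnetic charge densities. We show that it has a unique minimizer if the densities are locally bounded and decay in a weak sense. No smallness or symmetry is assumed, and a uniform external field is allowed. The minimizer is locally H\"older continuous, solves the static field equations and satisfies $|\bD\times\bB|<1$. In contrast with electrostatics, the minimizer can be unbounded for densities that lie in $L^p$ for every finite $p$. The main tool is an interior derivative estimate for spacelike graphs of arbitrary codimension. It also yields a Bartnik--Simon theorem in codimension two.
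\end{abstract}
\maketitle


\section{Introduction}\label{section:intro}

Let $\R^{n,m}$ denote $\R^n\times\R^m$ with the quadratic form $\QQ(x,t):=|x|^2-|t|^2$. The graph of a map $u:\Omega\to\R^m$, $\Omega\subset\R^n$, inherits from $\R^{n,m}$ the metric
\begin{equation*}
g:=I-Du^TDu.
\end{equation*}
This metric is Riemannian exactly where the operator norm $|Du|_\op$ is less than one. We call $u$ \emph{strictly spacelike} if $u\in C^1$ and $|Du|_\op<1$ at every point, and we then write
\begin{equation*}
\nu:=\frac{1}{\sqrt{1-|Du|_\op^2}}.
\end{equation*}
A \emph{light segment} of a $1$-Lipschitz map $u$ is a segment $[x,y]$, $x\neq y$, with $|u(x)-u(y)|=|x-y|$. The area element of the graph is $1-F(Du)$, where
\begin{equation*}
F(P):=1-\sqrt{\det(I-PP^T)},\qquad |P|_\op\leq1.
\end{equation*}
The formal Euler--Lagrange system of $\int F(Du)-\rho\cdot u\dx$ is
\begin{equation}\label{eq:main}
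-\div DF(Du)=-\div\big(\sqrt{\det g}\,Du\,g^{-1}\big)=\rho.
\end{equation}
A minimizer need not satisfy \eqref{eq:main}, because the constraint $|Du|_\op\leq 1$ may be active.

For $m=1$, \eqref{eq:main} is the prescribed Lorentz mean curvature equation, and also the equation of Born--Infeld electrostatics. Bartnik and Simon \cite{BS} solved its Dirichlet problem for bounded $\rho$: the minimizer is a strictly spacelike solution away from the light segments that join boundary points. In $\R^n$, $n\geq3$, one minimizes among the $1$-Lipschitz functions in $D^{1,2}_0(\R^n)$, the completion of $C_c^\infty(\R^n)$ in the norm $\Vert Du\Vert_2$. Locally bounded charges were treated by Bonheure, d'Avenia and Pomponio \cite{BdAP}. For integrable charges, Haarala proved the following; see also Bonheure and Iacopetti \cite{BI19,BI23}.

\begin{theorem}{(\cite[Theorem 1.3]{H})}\label{th:H}
Let $m=1$ and $\rho\in D^{1,2}_0(\R^n)^*\cap L^p(\R^n)$, where $p>n\geq3$. Then the minimizer $u$ solves \eqref{eq:main}, $\Vert Du\Vert_\infty<1$, and $u\in C^{1,\alpha}(\R^n)$ for some $\alpha>0$.
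\end{theorem}

Byeon, Ikoma, Malchiodi and Mari \cite{BIMM} constructed light segments for densities in $L^p$, $p<n-1$. De Filippis and Mingione \cite{DM} recently excluded them for densities in $L^{n-1}_{loc}$, and obtained the derivative bound in the borderline Lorentz space $L(n,1)$. Thus the thresholds for regularity are known in the scalar case.

\bigskip
\noindent
These results describe an electric field in the absence of a magnetic one. The theory of Born and Infeld \cite{BoI} couples the two. In suitable units its energy density is
\begin{equation*}
W=\sqrt{1+|\bD|^2+|\bB|^2+|\bD\times\bB|^2}-1,
\end{equation*}
and the static fields generated by electric and magnetic charge densities $\rho_e$ and $\rho_m$ satisfy
\begin{equation}\label{eq:physical}
\div\bD=\rho_e,\quad \div\bB=\rho_m,\quad \curl\bE=\curl\bH=0,\qquad
\bE=\frac{\partial W}{\partial\bD},\quad \bH=\frac{\partial W}{\partial\bB}.
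\end{equation}
The coupling matters even if $\rho_m=0$, for instance when electric charges are placed in an external magnetic field.

Let $Z$ be the matrix with rows $-\bD$ and $-\bB$, and let $\rho=(\rho_e,\rho_m)$. The problem then makes sense in every dimension $n\geq3$. For $Z\in\R^{2\times n}$ we put
\begin{equation*}
W(Z):=\sqrt{\det(I+ZZ^T)}-1,\qquad J(Z):=\sqrt{\det(ZZ^T)},
\end{equation*}
so that $J(Z)=|\bD\times\bB|$ when $n=3$. The system \eqref{eq:physical} becomes
\begin{equation}\label{eq:static}
-\div Z=\rho,\qquad \curl DW(Z)=0.
\end{equation}

There are two variational approaches to \eqref{eq:static}, and each meets an obstacle. One may minimize the energy under the constraint $-\div Z=\rho$. But the Hessian of $W$ is indefinite where $J>1$, and the constraint does not prevent oscillations in the bad directions, since every $2\times n$ matrix has a kernel. So the direct method does not apply. Alternatively, one may write $DW(Z)=Du$ for a pair of potentials $u:\R^n\to\R^2$. Where $J<1$ this turns \eqref{eq:static} into \eqref{eq:main} with $m=2$; see Gibbons \cite[Section 3.4]{G}. The integrand $F$ is convex for $m=2$, but the gradient constraint is now a more serious difficulty than for $m=1$. The scalar comparison principle is lost. Moreover, $DF$ need not blow up at the constraint: if $P$ has orthonormal rows, then $DF(sP)=sP$ for $0\leq s<1$.

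As far as we know, there has been no existence theorem for \eqref{eq:physical} with general large sources. Kiessling constructed stationary fields for small regular charges and currents \cite{K1}, and proved uniqueness when one of these two sources vanishes \cite{K2}. Yang \cite{Y} found explicit fields for arbitrary $\rho_e$ and $\rho_m$, but without radial symmetry his $\bE$ and $\bH$ are in general not curl free. For $\rho=0$, the Dirichlet problem for \eqref{eq:main} was solved in every codimension by Thorpe \cite{T} for small data, and by Li \cite{L} for smooth acausal data on smooth domains. Li's derivative bound uses the nonnegative Ricci curvature of maximal submanifolds, which is not available when $\rho\neq0$.

We now formulate the problem. Except in Section \ref{section:apriori}, we assume $n\geq3$ and $m=2$. Fix a uniform external field $Z_0$ with $J(Z_0)<1$ and let $P_0:=DW(Z_0)$; then $|P_0|_\op<1$ by Lemma \ref{lm:fenchel}. This includes $Z_0=0$, and a purely magnetic field of any strength. Define
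\begin{align*}
W_0(Z)&:=W(Z)-W(Z_0)-\langle P_0,Z-Z_0\rangle,\\
F_0(Q)&:=F(P_0+Q)-F(P_0)-\langle Z_0,Q\rangle,\\
\X&:=\big\{v\in D_0^{1,2}(\R^n;\R^2):|P_0+Dv|_\op\leq1\text{ a.e.}\big\}.
\end{align*}
We will see that $W_0$ and $F_0$ are nonnegative. We call an $\R^2$-valued distribution $\rho$ \emph{admissible} if it is the sum of an element of $(D_0^{1,2})^*$ and a finite measure, and we denote by $\Vert\rho\Vert_*$ the norm of this sum of spaces. Every $\rho\in L^q$ with $1\leq q\leq 2n/(n+2)$ is admissible. The two functionals are
\begin{equation*}
\mathcal E(Z):=\int_{\R^n}W_0(Z)\dx,\qquad I_\rho(v):=\int_{\R^n}F_0(Dv)\dx-\langle\rho,v\rangle.
\end{equation*}
For admissible $\rho$, the functional $I_\rho$ has a unique minimizer $v\in\X$ (Lemma \ref{lm:minimizer}). We call $u(x):=P_0x+v(x)$ the \emph{potential} of $\rho$. Our main result says that bounded charges, however large, never drive the field out of the region $J<1$.

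\begin{theorem}\label{th:main}
Let $\rho\in L^\infty_{loc}(\R^n;\R^2)$ be admissible and let $u$ be its potential.
\begin{enumerate}
\item[i)] The map $u$ is strictly spacelike, belongs to $W^{2,p}_{loc}$ for every $p<\infty$, and solves \eqref{eq:main}. It is smooth in every open set in which $\rho$ is smooth.
\item[ii)] The field $Z:=DF(Du)$ has finite energy and is the unique minimizer of $\mathcal E$ among all locally integrable fields with $-\div Z=\rho$.
\item[iii)] The field $Z$ solves \eqref{eq:static} and satisfies $J(Z)<1$ everywhere. It is the only finite energy solution of \eqref{eq:static} with $J\leq1$ a.e.
\item[iv)] If $\rho\in L^\infty$, then $\nu\leq\exp\big(C(1+\Vert\rho\Vert_\infty^2)\big)$ in $\R^n$, where $C=C(n,Z_0,\Vert\rho\Vert_*)$.
\end{enumerate}
\end{theorem}

In view of Theorem \ref{th:H}, one might expect $\rho\in L^p$ with $p>n$ to be enough. This is false, and no finite exponent suffices.

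\begin{theorem}\label{th:example}
Let $Z_0=0$. There is a compactly supported $\rho$, belonging to $L^p(\R^n;\R^2)$ for every $p<\infty$, whose potential is an isometry on a two-dimensional disc, and for which the minimizer of $\mathcal E$ is not locally bounded.
\end{theorem}

For singular charges we can locate the set where regularity may fail. Given a closed set $\Sigma$ and a map $u$ defined on $\Sigma$, let
\begin{equation*}
K(u,\Sigma):=\bigcup\big\{\conv\{x_1,x_2,x_3\}:x_i\in\Sigma,\ |u(x_i)-u(x_j)|=|x_i-x_j|\text{ for all }i,j\big\}.
\end{equation*}
The points $x_i$ need not be distinct. Thus $K(u,\Sigma)$ consists of $\Sigma$ and of certain segments and triangles with vertices in $\Sigma$.

\begin{theorem}\label{th:singular}
Let $\rho$ be admissible and locally bounded in the complement of a closed set $\Sigma$, and let $u$ be its potential. Then $K:=K(u,\Sigma)$ is closed and contains all light segments of $u$. In $\R^n\setminus K$ the map $u$ is a strictly spacelike solution of \eqref{eq:main}, of class $W^{2,p}_{loc}$ for every $p<\infty$.

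Moreover, there is $C=C(n,Z_0)$ with the following property. If $\rho=\sum_{i=1}^Na_i\delta_{x_i}$, $a_i\in\R^2$, $\Sigma=\{x_1,\dots,x_N\}$ and
\begin{equation}\label{eq:separated}
|x_i-x_j|>C\big(|a_1|+\dots+|a_N|\big)^{\frac1{n-1}}\quad\text{for all }i\neq j,
\end{equation}
then $K=\Sigma$, equation \eqref{eq:main} holds weakly in $\R^n$, and $DF(Du)$ is the unique minimizer of $\mathcal E$ with charge $\rho$.
\end{theorem}

In particular, an electric point charge in a uniform magnetic field of any strength generates a static field that is smooth away from the charge. The same arguments extend the theorem of Bartnik and Simon to codimension two, for $1$-Lipschitz boundary data.

\begin{theorem}\label{th:dirichlet}
Let $\Omega\subset\R^n$ be a bounded open set, let $\varphi:\partial\Omega\to\R^2$ be $1$-Lipschitz and let $\rho\in L^\infty(\Omega;\R^2)$. Then $\int_\Omega F(Du)-\rho\cdot u\dx$ has a unique minimizer among the $1$-Lipschitz maps $u:\overline\Omega\to\R^2$ with $u=\varphi$ on $\partial\Omega$. In the open set $\Omega\setminus K(\varphi,\partial\Omega)$ the minimizer is a strictly spacelike solution of \eqref{eq:main}, of class $W^{2,p}_{loc}$ for every $p<\infty$.
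\end{theorem}

We do not decide whether \eqref{eq:static} can have further solutions with $J>1$ somewhere. Currents are covered only when they are small; see Remark \ref{rm:currents}.

The proofs rest on the interior estimate of Section \ref{section:apriori}. For a solution of \eqref{eq:main} in $B(x_0,R)$ with $|\rho|\leq\Lambda$, it says that
\begin{equation*}
\max_{\partial B(x_0,R)}|u-u(x_0)|\leq(1-\theta)R\quad\Longrightarrow\quad\nu(x_0)\leq(2/\theta)^{C(n)(1+\Lambda^2R^2)}.
\end{equation*}
The estimate holds in every codimension for graphs whose mean curvature vector has length at most $\Lambda\nu$. We need to allow this growth, because for $m=2$ a bounded charge does not give bounded mean curvature. Unlike \cite{BS,H}, we do not differentiate the equation. We apply the maximum principle to the squared pseudo-distance between two points of the graph. Doubling the variables is a classical device for scalar equations \cite{IL,AC}, and our cut-off is modelled on that of Korevaar \cite{Ko}. It works for our system because in $\R^{n,m}$ a difference between the two tangent planes contributes a term of favourable sign (Lemma \ref{lm:frames}).

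Section \ref{section:prelim} contains the variational preliminaries. In Section \ref{section:proof} we solve the system for smooth data by the method of continuity, and deduce Theorems \ref{th:main}, \ref{th:singular} and \ref{th:dirichlet} by approximation. In Section \ref{section:examples} we prove Theorem \ref{th:example} and show that the power of $\Lambda R$ in the interior estimate is optimal.


\section{Preliminaries and notation}\label{section:prelim}

\subsection*{Notation}
We write $a\cdot b$ for the Euclidean product of vectors. For matrices, $\langle P,Q\rangle:=\tr(PQ^T)$ and $|P|^2:=\langle P,P\rangle$. Divergence and curl act on rows. We identify symmetric matrices with bilinear forms, and put
\begin{equation*}
\gamma(P):=I-PP^T.
\end{equation*}
The norm of $L^p(\Omega)$ is $\Vert\cdot\Vert_{p,\Omega}$ and the H\"older seminorm is $[\,\cdot\,]_{\alpha,\Omega}$. Functions in $C^{0,\alpha}$ are bounded. For a $1$-Lipschitz map $u$ we define
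\begin{equation*}
\sigma(x,y):=|x-y|^2-|u(x)-u(y)|^2\geq0.
\end{equation*}

\subsection*{The two integrands}
The next two lemmas use $m=2$.

\begin{lemma}\label{lm:convex}
The function $F$ is convex on $\{|P|_\op\leq1\}$. If $|P\pm Q|_\op\leq1$, $F(P+Q)+F(P-Q)=2F(P)$ and $\gamma(P)$ does not have rank one, then $Q=0$. For $|P|_\op<1$ we have
\begin{equation}\label{eq:legendre}
D^2F(P)(Q,Q)\geq\sqrt{\det\gamma(P)}\,|Q|^2.
\end{equation}
\end{lemma}

\begin{proof}
The average of $\gamma(P+Q)$ and $\gamma(P-Q)$ is $\gamma(P)-QQ^T$, which is therefore nonnegative. The function $\sqrt{\det}$ is concave and increasing on nonnegative $2\times2$ matrices. Hence
\begin{equation*}
\tfrac12\big(F(P+Q)+F(P-Q)\big)-F(P)\geq\sqrt{\det\gamma(P)}-\sqrt{\det(\gamma(P)-QQ^T)}\geq0.
\end{equation*}
If $\gamma(P)>0$, the last inequality is strict unless $Q=0$. If $\gamma(P)=0$, then $QQ^T\leq0$ and so $Q=0$. Replacing $Q$ by $tQ$ and letting $t\to0$ gives $D^2F(P)(Q,Q)\geq\sqrt{\det\gamma}\,\tr(\gamma^{-1}QQ^T)$. This implies \eqref{eq:legendre}, since $\gamma\leq I$.
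\end{proof}

Although $W$ is not convex, it has a supporting plane at each point of $\{J\leq1\}$.

\begin{lemma}\label{lm:fenchel}
For all $Z,P\in\R^{2\times n}$ with $|P|_\op\leq1$ we have
\begin{equation}\label{eq:fenchel}
W(Z)+F(P)\geq\langle Z,P\rangle.
\end{equation}
\begin{enumerate}
\item[i)] If $J(Z)\leq1$ and $P=DW(Z)$, then $|P|_\op\leq1$ and equality holds in \eqref{eq:fenchel}. If $J(Z)<1$, then $|P|_\op<1$.
\item[ii)] If $|P|_\op<1$, then equality holds in \eqref{eq:fenchel} if and only if $Z=DF(P)$. In this case $P=DW(Z)$ and $J(Z)=J(P)<1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $z_1\geq z_2$ and $p_1\geq p_2$ be the singular values of $Z$ and $P$. By von Neumann's trace inequality, $\langle Z,P\rangle\leq z_1p_1+z_2p_2$. Two applications of the Cauchy--Schwarz inequality give
\begin{equation*}
z_1p_1+z_2p_2+\sqrt{(1-p_1^2)(1-p_2^2)}\leq z_1p_1+\sqrt{1+z_2^2-p_1^2}\leq\sqrt{(1+z_1^2)(1+z_2^2)},
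\end{equation*}
which proves \eqref{eq:fenchel}. For the rest we may assume, by orthogonal invariance, that the given matrix is diagonal with nonnegative entries. Let $\{i,j\}=\{1,2\}$. The matrix $P=DW(Z)$ is diagonal, with
\begin{equation*}
p_i=z_i\sqrt{\frac{1+z_j^2}{1+z_i^2}},\qquad 1-p_i^2=\frac{1-z_1^2z_2^2}{1+z_i^2},
\end{equation*}
and i) follows by substitution. Likewise $Z=DF(P)$ is diagonal, with
\begin{equation*}
z_i=p_i\sqrt{\frac{1-p_j^2}{1-p_i^2}},\qquad 1+z_i^2=\frac{1-p_1^2p_2^2}{1-p_i^2}.
\end{equation*}
Thus $z_1z_2=p_1p_2$ and $DW(Z)=P$, and equality holds by i). Conversely, if equality holds and $|P|_\op<1$, then $P$ is an interior minimum point of $F-\langle Z,\cdot\rangle$, so $Z=DF(P)$.
\end{proof}

In particular $Z_0=DF(P_0)$ and $W(Z_0)+F(P_0)=\langle Z_0,P_0\rangle$. Hence \eqref{eq:fenchel} with $P=P_0+Q$ can be rewritten as
\begin{equation}\label{eq:fenchel0}
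W_0(Z)+F_0(Q)\geq\langle Z-Z_0,Q\rangle,
\end{equation}
with the same cases of equality. There are $c,C>0$, depending on $n$ and $Z_0$, such that
\begin{equation}\label{eq:growth}
c|Q|^2\leq F_0(Q)\leq C|Q|^2,\qquad W_0(Z)\geq c\min\big\{|Z-Z_0|,|Z-Z_0|^2\big\}.
\end{equation}
Indeed, the bounds for $F_0$ hold near $0$ by \eqref{eq:legendre}, and they extend to its bounded domain because $F_0$ is convex and bounded. The bound for $W_0$ follows by taking a small multiple of $Z-Z_0$ for $Q$ in \eqref{eq:fenchel0}.

\subsection*{The variational problems}
Every $v\in\X$ is $2$-Lipschitz and lies in $L^{2n/(n-2)}$, so it tends to zero at infinity. Moreover, $|v|\geq\Vert v\Vert_\infty/2$ on a ball of radius $\Vert v\Vert_\infty/4$. The Sobolev inequality therefore gives
\begin{equation}\label{eq:sup}
\Vert v\Vert_\infty^n\leq C(n)\Vert Dv\Vert_2^2.
\end{equation}
Fix $\chi\in C_c^\infty(\R^n)$ with $0\leq\chi\leq1$ and $\chi=1$ in $B(0,1)$. Let $\chi_j:=\chi(\cdot/j)$, and let $\phi_j$ be a standard mollifier supported in $B(0,1/j)$. For $v\in\X$, the maps $\chi_j(\phi_j*v)$ converge to $v$ uniformly and in $D_0^{1,2}$, and their derivatives converge boundedly almost everywhere. In particular, $\langle\rho,v\rangle$ does not depend on how an admissible $\rho$ is decomposed.

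The comparison with $(1-t)v$ in the next proof comes from \cite[Proposition 2.7]{BdAP}.

\begin{lemma}\label{lm:minimizer}
Let $\rho$ be admissible. Then $I_\rho$ has a unique minimizer $v\in\X$, and every minimizing sequence converges to $v$ locally uniformly. We have
\begin{equation*}
\Vert Dv\Vert_2+\Vert v\Vert_\infty\leq M,
\end{equation*}
where $M\geq1$ depends only on $n$, $Z_0$ and an upper bound for $\Vert\rho\Vert_*$. If the potential $u$ satisfies $|Du|_\op<1$ a.e., then $\mathcal E(DF(Du))<\infty$.
\end{lemma}

\begin{proof}
By \eqref{eq:growth} and \eqref{eq:sup},
\begin{equation*}
I_\rho(w)\geq c\Vert Dw\Vert_2^2-C\Vert\rho\Vert_*\big(\Vert Dw\Vert_2+\Vert Dw\Vert_2^{2/n}\big),\qquad w\in\X.
\end{equation*}
So every minimizing sequence has a subsequence that converges weakly in $D_0^{1,2}$, boundedly and locally uniformly. The limit $v$ is a minimizer by convexity. The bound follows from $I_\rho(v)\leq I_\rho(0)=0$.

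For $0<t<1$ let $\Delta_t:=t^{-1}\big(F_0(Dv)-F_0((1-t)Dv)\big)$. Then $\Delta_t\geq0$ by convexity, and $\int\Delta_t\dx\leq\langle\rho,v\rangle$ by minimality. We have
\begin{equation*}
\gamma\big(P_0+(1-t)Dv\big)\geq(1-t)\gamma(Du)+t\gamma(P_0).
\end{equation*}
At a point where $\gamma(Du)$ has rank one, the determinant of the right hand side is at least a positive multiple of $t$, so $\Delta_t\to\infty$ as $t\to0$. By Fatou's lemma such points form a null set. At a point where $\gamma(Du)>0$, we have $\Delta_t\to\langle Z-Z_0,Dv\rangle\geq W_0(Z)$ with $Z=DF(Du)$, by the equality in \eqref{eq:fenchel0}. Fatou's lemma now gives the last assertion.

Finally, the midpoint of two minimizers is a minimizer, so the preceding paragraph applies to it. By Lemma \ref{lm:convex} the two minimizers have the same derivative almost everywhere. Hence the minimizer is unique, and every minimizing sequence converges to it.
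\end{proof}

\begin{lemma}\label{lm:approx}
Let $\rho$ be admissible and let $\rho_j:=\phi_j*(\chi_j\rho)\in C_c^\infty$. Then $\Vert\rho_j\Vert_*\leq C(n)\Vert\rho\Vert_*$, and the potentials of $\rho_j$ converge locally uniformly to the potential of $\rho$.
\end{lemma}

\begin{proof}
Write $\rho=\rho'+\rho''$, where $\rho'\in(D_0^{1,2})^*$ and $\rho''$ is a finite measure. Since $\Vert D\chi_j\Vert_n$ does not depend on $j$, the operators $w\mapsto\chi_j(\phi_j*w)$ are uniformly bounded on $D_0^{1,2}$. Their adjoints $\rho'\mapsto\rho'_j$ are thus uniformly bounded, and they converge to the identity on the dense subspace $C_c^\infty$. Hence $\rho'_j\to\rho'$ in norm. The mass of $\rho_j''$ is at most that of $\rho''$, and
\begin{equation*}
|\langle\rho_j''-\rho'',w\rangle|\leq\tfrac2j|\rho''|(\R^n)+\Vert w\Vert_\infty|\rho''|\big(\R^n\setminus B(0,j)\big),\qquad w\in\X.
\end{equation*}
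So $I_{\rho_j}\to I_\rho$ uniformly on bounded subsets of $\X$. The minimizers of $I_{\rho_j}$ are bounded, and therefore form a minimizing sequence for $I_\rho$.
\end{proof}

\begin{lemma}\label{lm:duality}
Let $\rho$ be admissible, $v\in\X$ and $u=P_0x+v$. Suppose that $|Du|_\op<1$ a.e., and that $Z:=DF(Du)$ has finite energy and satisfies $-\div Z=\rho$. Then $u$ is the potential of $\rho$, and $Z$ is the unique minimizer of $\mathcal E$ with charge $\rho$. Moreover, $Z$ is the only finite energy solution of \eqref{eq:static} with $J\leq1$ a.e.
\end{lemma}

\begin{proof}
Let $Z'$ have finite energy and $-\div Z'=\rho$. By \eqref{eq:growth}, $Z'-Z_0\in L^1+L^2$. Testing with $\chi_j(\phi_j*w)$ and letting $j\to\infty$, we get $\int\langle Z'-Z_0,Dw\rangle\dx=\langle\rho,w\rangle$ for all $w\in\X$. By \eqref{eq:fenchel0},
\begin{equation}\label{eq:gap}
\mathcal E(Z')+I_\rho(w)=\int_{\R^n}W_0(Z')+F_0(Dw)-\langle Z'-Z_0,Dw\rangle\dx\geq0.
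\end{equation}
For $w=v$, equality holds if and only if $Z'=Z$ a.e., by Lemma \ref{lm:fenchel} ii). So $v$ minimizes $I_\rho$, and $Z$ is the unique minimizer of $\mathcal E$. The same lemma shows that $DW(Z)=Du$ and $J(Z)<1$ a.e.

Suppose that $Z'$ also solves \eqref{eq:static} and that $J(Z')\leq1$. Then $P':=DW(Z')$ satisfies $|P'|_\op\leq1$, and so $|P'-P_0|\leq C\min\{1,|Z'-Z_0|\}$. Thus $P'-P_0$ is curl free and square integrable, and it equals $Dw$ for some $w\in\X$. For this $w$, equality holds in \eqref{eq:gap} by Lemma \ref{lm:fenchel} i). Hence $\mathcal E(Z')=-I_\rho(w)\leq\mathcal E(Z)$, and $Z'=Z$.
\end{proof}

\subsection*{Light segments}
A \emph{leaf} of a $1$-Lipschitz map $u:\R^n\to\R^2$ is a maximal set $L$ such that $\sigma=0$ on $L\times L$. By Zorn's lemma, every set on which $u$ is an isometry lies in a leaf. The following facts are known (see \cite{C}); we include the short proof.

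\begin{lemma}\label{lm:leaves}
Every leaf $L$ is closed and convex, has dimension at most two, and $u$ is affine on it. If $y$ lies in the relative interior of $L$, then $L=\{x:\sigma(x,y)=0\}$.
\end{lemma}

\begin{proof}
Let $y_0,y_1\in L$, $Y_i:=(y_i,u(y_i))$, $0<t<1$ and $y_t:=(1-t)y_0+ty_1$. Since $\QQ(Y_0-Y_1)=0$, we have for every $X\in\R^{n,2}$
\begin{equation*}
\QQ\big(X-(1-t)Y_0-tY_1\big)=(1-t)\QQ(X-Y_0)+t\QQ(X-Y_1).
\end{equation*}
For $X=(y_t,u(y_t))$ the right hand side is nonnegative, while the left hand side is $-|u(y_t)-(1-t)u(y_0)-tu(y_1)|^2$. So $u$ is affine on $[y_0,y_1]$, and the identity gives
\begin{equation}\label{eq:affine}
\sigma(x,y_t)=(1-t)\sigma(x,y_0)+t\sigma(x,y_1),\qquad x\in\R^n.
\end{equation}
By maximality, $L$ is convex and closed. Its dimension is at most two because $u$ maps it affinely and isometrically into $\R^2$. If $y$ is in the relative interior and $\sigma(x,y)=0$, then \eqref{eq:affine} shows that $\sigma(x,\cdot)$ vanishes on $L$. Hence $x\in L$.
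\end{proof}

\subsection*{Classical results}
We use two linear estimates on concentric balls $B_R\subset B_{2R}$. First, if $a^{ij}\partial_{ij}w=f$ in $B_{2R}$, where $(a^{ij})$ is uniformly elliptic and $w\in W^{2,p}(B_{2R})$, $1<p<\infty$, then
\begin{equation}\label{eq:CZ}
\Vert w\Vert_{W^{2,p}(B_R)}\leq C\big(\Vert w\Vert_{p,B_{2R}}+\Vert f\Vert_{p,B_{2R}}\big).
\end{equation}
Here $C$ depends on $n$, $p$, $R$, the ellipticity constants and the modulus of continuity of $a^{ij}$ \cite[Theorem 9.11]{GT}. Second, let $w\in W^{1,2}(B_{2R};\R^2)$ solve $\div(\mathbb A\,Dw)=\div G$, where $\mathbb A$ is uniformly positive definite on $\R^{2\times n}$ and $\mathbb A,G\in C^{0,1/2}$. Then
\begin{equation}\label{eq:schauder}
\Vert Dw\Vert_{C^{0,1/2}(B_R)}\leq C\big(\Vert Dw\Vert_{2,B_{2R}}+\Vert G\Vert_{C^{0,1/2}(B_{2R})}\big),
\end{equation}
where $C$ depends on $n$, $R$, the ellipticity constant and the H\"older norm of $\mathbb A$ \cite[Chapter 5]{GM}. By difference quotients and the usual bootstrap, a strictly spacelike $C^{1,1/2}_{loc}$ solution of \eqref{eq:main} is smooth wherever $\rho$ is smooth.

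We also need the Bernstein theorem in higher codimension.

\begin{theorem}{(\cite{I})}\label{th:bernstein}
A complete $n$-dimensional spacelike submanifold of $\R^{n,m}$ with zero mean curvature is totally geodesic.
\end{theorem}


\section{\textit{A priori} derivative estimate}\label{section:apriori}

In this section $n\geq2$, and $m\geq1$ is arbitrary unless stated otherwise. For a strictly spacelike map $u$ of class $C^2$ we write
\begin{equation*}
A:=g^{-1},\qquad\gamma:=\gamma(Du),\qquad\LL:=\sum_{i,j}A^{ij}\partial_{ij}.
\end{equation*}
The largest eigenvalue of $A$ is $\nu^2$, so that $\nu^2\leq\tr A\leq n\nu^2$. The mean curvature vector of the graph is the normal part of $(0,\LL u)$, and its length is $(\gamma^{-1}(\LL u,\LL u))^{1/2}$. We assume that this length is at most $\Lambda\nu$, that is,
\begin{equation}\label{eq:H}
|\zeta\cdot\LL u|\leq\Lambda\nu\sqrt{\gamma(\zeta,\zeta)}\quad\text{for all }\zeta\in\R^m.
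\end{equation}

\begin{theorem}\label{th:apriori}
Let $u\in C^2(\overline{B(x_0,R)};\R^m)$ be strictly spacelike in the closed ball and satisfy \eqref{eq:H}. Suppose that, for some $\theta\in(0,1]$,
\begin{equation}\label{eq:coarse}
|u(x)-u(x_0)|\leq(1-\theta)R\quad\text{for all }x\in\partial B(x_0,R).
\end{equation}
Then
\begin{equation*}
\nu(x_0)\leq(2/\theta)^{C(1+\Lambda^2R^2)},
\end{equation*}
where $C=C(n)>0$.
\end{theorem}

We first check that the theorem applies to the Born--Infeld system.

\begin{lemma}\label{lm:nondiv}
Let $m=2$. A strictly spacelike map of class $C^2$ solves \eqref{eq:main} if and only if
\begin{equation}\label{eq:nondiv}
\sqrt{\det\gamma}\,\LL u=-\gamma\rho.
\end{equation}
In that case \eqref{eq:H} holds at every point where $|\rho|\leq\Lambda$.
\end{lemma}

\begin{proof}
Let $S:=\sqrt{\det g}\,A$ and $Z:=DF(Du)=Du\,S$. Then $S=Du^TZ+(1-F(Du))I$, and the chain rule gives $\div S=Du^T\div Z$. Hence
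\begin{equation*}
\div Z=\sqrt{\det g}\,\LL u+Du\,Du^T\div Z.
\end{equation*}
Since $\det g=\det\gamma$, this proves the first claim. The two eigenvalues of $\gamma$ are $\nu^{-2}\leq\nu^2\det\gamma$. Therefore
\begin{equation*}
|\gamma(\zeta,\rho)|\leq\sqrt{\gamma(\zeta,\zeta)\gamma(\rho,\rho)}\leq|\rho|\,\nu\sqrt{\det\gamma}\sqrt{\gamma(\zeta,\zeta)},
\end{equation*}
which gives \eqref{eq:H}.
\end{proof}

The proof of Theorem \ref{th:apriori} uses three lemmas. In them we write
\begin{equation*}
z:=x-y,\qquad\zeta:=u(x)-u(y).
\end{equation*}
The first one bounds the metric in the direction of a chord by first derivatives of $\sigma$.

\begin{lemma}\label{lm:first}
Suppose that \eqref{eq:H} holds at $x$, and let $\kappa:=z\cdot D_x\sigma(x,y)-\sigma(x,y)$. Then, at the point $x$,
\begin{equation*}
g(z,z)\leq\kappa\qquad\text{and}\qquad|\zeta\cdot\LL u|\leq\Lambda\nu\sqrt\kappa.
\end{equation*}
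\end{lemma}

\begin{proof}
We have $\kappa=|z|^2+|\zeta|^2-2\zeta\cdot Du\,z$. Hence $\kappa-g(z,z)=|\zeta-Du\,z|^2$ and $\kappa-\gamma(\zeta,\zeta)=|z-Du^T\zeta|^2$.
\end{proof}

The second lemma is a maximum principle in one of the two variables. It takes the place of the barrier arguments of \cite{BS} and \cite[Section 3]{L}.

\begin{lemma}\label{lm:onepoint}
Fix $y$. Let $u$ and the function $\psi$ be of class $C^2$ near $x$, with $u$ strictly spacelike there, and let \eqref{eq:H} hold at $x$. Suppose that $e^{-\psi}\sigma(\cdot,y)$ has a positive local minimum at $x$, and that
\begin{equation}\label{eq:weight}
D^2\psi+\tfrac12D\psi\otimes D\psi>4\Lambda^2I\quad\text{at }x.
\end{equation}
Then $z\cdot D\psi(x)<8n$.
\end{lemma}

\begin{proof}
Suppose that $s:=z\cdot D\psi\geq8n$, and let $N:=\sqrt{A(D\psi,D\psi)}$. At $x$ we have
\begin{equation*}
D\sigma=\sigma D\psi,\qquad D^2\sigma\geq\sigma(D^2\psi+D\psi\otimes D\psi).
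\end{equation*}
In particular $\kappa=(s-1)\sigma\leq s\sigma$. By the Cauchy--Schwarz inequality and Lemma \ref{lm:first}, $s^2\leq g(z,z)N^2\leq s\sigma N^2$. So $8n\leq s\leq\sigma N^2$ and $\sqrt\kappa\leq\sigma N$. Since $D^2\sigma=2g-2\zeta\cdot D^2u$, it follows that
\begin{equation*}
\LL\sigma=2n-2\zeta\cdot\LL u\leq\sigma\big(\tfrac14N^2+2\Lambda\nu N\big)\leq\sigma\big(\tfrac12N^2+4\Lambda^2\nu^2\big).
\end{equation*}
On the other hand, \eqref{eq:weight} gives $\LL\sigma>\sigma(\frac12N^2+4\Lambda^2\tr A)$. As $\tr A\geq\nu^2$, this is a contradiction.
\end{proof}

The third lemma is where the signature of $\R^{n,m}$ helps. Its Euclidean analogue is false.

\begin{lemma}\label{lm:frames}
Let $\Pi$ and $\Pi'$ be $d$-dimensional subspaces of $\R^{d,m}$ on which $\QQ$ is positive definite. Then they have orthonormal bases $(X_i)$ and $(Y_i)$ such that $\QQ(X_i-Y_i)\leq0$ for every $i$.
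\end{lemma}

\begin{proof}
Write $\QQ(\cdot,\cdot)$ for the associated bilinear form. By the singular value decomposition, we can choose orthonormal bases with $\QQ(X_i,Y_j)=\lambda_i\delta_{ij}$ and $\lambda_i\geq0$. The vector $X_i-\lambda_iY_i$ is orthogonal to $\Pi'$, and $\QQ$ is negative definite on the orthogonal complement of $\Pi'$. Hence $1-\lambda_i^2=\QQ(X_i-\lambda_iY_i)\leq0$. Thus $\lambda_i\geq1$ and $\QQ(X_i-Y_i)=2-2\lambda_i\leq0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:apriori}]
Replacing $u$ by $R^{-1}u(x_0+R\,\cdot)$ and $\Lambda$ by $\Lambda R$, we may assume that $x_0=0$ and $R=1$. Let $\delta\in(0,\frac14]$ and $k:=C_0(1+\Lambda^2)$, where $C_0\geq32n$. Both $\delta$ and $C_0$ will be chosen at the end, depending only on $n$. Define
\begin{equation*}
\beta:=\frac{64}{\theta^2},\qquad\tau_0:=\frac{\delta^2}{4\beta},\qquad\tau(y):=\tau_0-\beta|y|^2,\qquad r_1:=1-\frac\theta8.
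\end{equation*}
Note that $|D\tau|\leq\delta$ on $\{\tau\geq0\}$, so the positive part $\tau_+$ is $\delta$-Lipschitz. We write $r:=|x-y|$ and $\eta:=r+\tau(y)$, and consider
\begin{equation*}
\Psi(x,y):=\frac{\sigma(x,y)}{r^2\eta^k}\qquad\text{on}\qquad U:=\{(x,y):0<r\leq r_1,\ \eta>0\}.
\end{equation*}
Since $r_1+\tau_0\leq1$, on $U$ we have $\eta\leq1$, $|y|<\theta/8$ and $|x|<1$. The quotient $\sigma/r^2$ has a positive lower bound, because $u$ is strictly spacelike in the closed ball. Hence $\epsilon:=\inf_U\Psi>0$. Letting $x$ tend to $y$ from every direction, we find
\begin{equation}\label{eq:diagonal}
\nu(y)^{-2}\geq\epsilon\,\tau(y)^k\quad\text{whenever }\tau(y)>0.
\end{equation}
We will show that $\epsilon\geq\theta/2$. Then \eqref{eq:diagonal} gives $\nu(0)^2\leq(2/\theta)(16/(\delta\theta))^{2k}$, which proves the theorem. Suppose from now on that $\epsilon<\theta/2$.

\textit{Step 1. The infimum is attained in the interior of $U$.} Along a minimizing sequence $\eta$ stays away from zero. If $x=y+r_1e$ with $|e|=1$, then $|x-e|\leq\theta/4$, and \eqref{eq:coarse} gives
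\begin{equation*}
|u(x)-u(y)|\leq\tfrac\theta4+(1-\theta)+\tfrac\theta8\leq(1-\tfrac\theta2)r_1.
\end{equation*}
So $\Psi\geq\theta/2>\epsilon$ where $r=r_1$.

It remains to exclude that $r\to0$ along a minimizing sequence. In that case there are a point $y_0$ with $\tau(y_0)>0$ and a unit vector $e$ such that $g_{y_0}(e,e)=\epsilon\tau(y_0)^k$. Take $x=y_0+re/2$ and $y=y_0-re/2$ with $r$ small. Since $u\in C^2$, we have $u(x)-u(y)=rDu(y_0)e+o(r^2)$. Also $\eta\geq\tau(y_0)+r/2$. Thus
\begin{equation*}
\Psi(x,y)\leq\frac{\epsilon\tau(y_0)^k+o(r)}{(\tau(y_0)+r/2)^k}<\epsilon
\end{equation*}
for small $r$, which is impossible.

In the rest of the proof $(x,y)$ is an interior minimum point, and
\begin{equation*}
e:=\frac{x-y}r,\qquad t:=\frac{kr}\eta>0,\qquad h:=\frac\sigma{r^2}=\epsilon\eta^k.
\end{equation*}

\textit{Step 2. The two points are close.} We apply Lemma \ref{lm:onepoint} to $\psi:=2\log r+k\log\eta$, regarded as a function of $x$. We have $D\psi=(2+t)e/r$. The eigenvalues of $D^2\psi+\frac12D\psi\otimes D\psi$ are
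\begin{equation*}
\frac{2+t}{r^2}\qquad\text{and}\qquad\frac1{r^2}\Big(2t+\frac{t^2}2-\frac{t^2}k\Big).
\end{equation*}
Both are at least $t/r^2=k/(r\eta)\geq k>4\Lambda^2$. The lemma gives
\begin{equation}\label{eq:t}
t<8n.
\end{equation}
Hence $r=t\eta/k\leq\eta/4$, and so $r\leq\tau(y)\leq\tau_0$. Since $\tau_+$ is $1$-Lipschitz, both $\tau(x)$ and $\tau(y)$ are at least $\eta-2r=\eta(1-2t/k)\geq\eta\exp(-4t/k)$. By \eqref{eq:diagonal} and \eqref{eq:t},
\begin{equation}\label{eq:nuh}
h\nu(x)^2\leq C_1,\qquad h\nu(y)^2\leq C_1,\qquad\text{where }C_1:=\exp(32n).
\end{equation}

\textit{Step 3. First derivatives.} Let $\Phi:=\epsilon r^2\eta^k$. The function $\sigma-\Phi$ has a local minimum, equal to zero, at $(x,y)$. Therefore
\begin{equation*}
(x-y)\cdot D_x\sigma=(2+t)\sigma,\qquad(y-x)\cdot D_y\sigma=\big(2+t-t\,e\cdot D\tau(y)\big)\sigma.
\end{equation*}
We apply Lemma \ref{lm:first} at $x$ and, with the two points exchanged, at $y$. In both cases $\kappa\leq(1+\frac54t)hr^2$. Recall that $A(e,e)g(e,e)\geq1$ and $r\leq t/k$. Using \eqref{eq:t} and \eqref{eq:nuh}, we obtain at both $x$ and $y$
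\begin{equation}\label{eq:firstorder}
hA(e,e)\geq\frac1{1+\frac54t},\qquad|\zeta\cdot\LL u|\leq C_2\frac{\Lambda t}k,
\end{equation}
where $C_2:=\sqrt{(1+10n)C_1}$.

\textit{Step 4. Second derivatives.} Let $a,b\in\R^n$. A dot denotes the derivative at $s=0$ along $s\mapsto(x+sa,y+sb)$. We have
\begin{equation*}
\dot r=e\cdot(a-b),\qquad\ddot r\geq0,\qquad|\dot\tau|\leq\delta|b|,\qquad r\ddot\tau=-2\beta r|b|^2\geq-\tfrac12\delta^2|b|^2,
\end{equation*}
where the last inequality uses $r\leq\tau_0$. Consequently,
\begin{align*}
\tfrac12\ddot\Phi&=h\Big(|a-b|^2+2t\dot r\dot\eta+\tfrac12tr\ddot\eta+\tfrac{k-1}{2k}t^2\dot\eta^2\Big)\\
&\geq h\Big(\dot r^2+2t\dot r^2+2t\dot r\dot\tau-\tfrac14t\delta^2|b|^2\Big)\\
&\geq h\big(1+\tfrac32t\big)\dot r^2-3\delta^2ht|b|^2.
\end{align*}
Put $X:=(a,Du(x)a)$ and $Y:=(b,Du(y)b)$. The inequality $\ddot\sigma\geq\ddot\Phi$ gives
\begin{equation}\label{eq:secondorder}
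\begin{aligned}
\QQ(X-Y)-\zeta\cdot D^2u(x)(a,a)&+\zeta\cdot D^2u(y)(b,b)\\
&\geq h\big(1+\tfrac32t\big)\big(e\cdot(a-b)\big)^2-3\delta^2ht|b|^2.
\end{aligned}
\end{equation}

Apply Lemma \ref{lm:frames} in $e^\perp\times\R^m$ to the graphs of $Du(x)$ and $Du(y)$ over $e^\perp$. We obtain bases $a_2,\dots,a_n$ and $b_2,\dots,b_n$ of $e^\perp$, orthonormal for $g_x$ and $g_y$ respectively, such that $\QQ(X-Y)\leq0$ for each pair $(a_i,b_i)$. Complete them by vectors $a_1$ and $b_1$ to orthonormal bases of $(\R^n,g_x)$ and $(\R^n,g_y)$. Then
\begin{equation*}
\sum_{i=1}^na_i\otimes a_i=A_x,\quad\sum_{i=1}^nb_i\otimes b_i=A_y,\quad(e\cdot a_1)^2=A_x(e,e),\quad(e\cdot b_1)^2=A_y(e,e).
\end{equation*}
We sum \eqref{eq:secondorder} over the $n+1$ pairs $(a_1,0)$, $(0,b_1)$, $(a_2,b_2),\dots,(a_n,b_n)$. For the first two, $\QQ(X-Y)=1$. Thus
\begin{equation*}
2-\zeta\cdot\LL u(x)+\zeta\cdot\LL u(y)\geq h\big(1+\tfrac32t\big)\big(A_x(e,e)+A_y(e,e)\big)-3\delta^2ht\tr A_y.
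\end{equation*}
By \eqref{eq:firstorder} and \eqref{eq:nuh},
\begin{equation*}
2+2C_2\frac{\Lambda t}k\geq2\,\frac{1+\frac32t}{1+\frac54t}-3nC_1\delta^2t=2+\frac{2t}{4+5t}-3nC_1\delta^2t.
\end{equation*}
We subtract $2$, divide by $t$, and use \eqref{eq:t} and $2\Lambda\leq1+\Lambda^2$. This gives
\begin{equation*}
\frac1{2+20n}\leq\frac{C_2}{C_0}+3nC_1\delta^2.
\end{equation*}
The constants $C_1$ and $C_2$ depend only on $n$. So the last inequality is false when $C_0=C_0(n)$ is large and $\delta=\delta(n)$ is small. Hence $\epsilon\geq\theta/2$.
\end{proof}

For a system, a bound on $\nu$ does not give H\"older continuity of $Du$ through the De Giorgi--Nash theorem. We use a standard blow-up argument instead.

\begin{lemma}\label{lm:holder}
Let $m=2$, and let $u$ be a smooth strictly spacelike solution of \eqref{eq:main} in $\overline{B(x_0,R)}$ with $\nu\leq\nu_0$ and $|\rho|\leq\Lambda$. Then, for every $p\in(1,\infty)$,
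\begin{equation*}
[Du]_{1/2,B(x_0,R/2)}+\Vert D^2u\Vert_{p,B(x_0,R/4)}\leq C(n,p,\nu_0,\Lambda,R).
\end{equation*}
\end{lemma}

\begin{proof}
We have $I\leq A\leq\nu_0^2I$, and $|\LL u|\leq\Lambda\nu_0$ by Lemma \ref{lm:nondiv}. By \eqref{eq:CZ} it is enough to bound
\begin{equation*}
H(u):=\sup_{x\neq y}\min\{d(x),d(y)\}^{1/2}\frac{|Du(x)-Du(y)|}{|x-y|^{1/2}},
\end{equation*}
where $d$ is the distance to $\partial B(x_0,R)$. Suppose that $H_j:=H(u_j)\to\infty$ for a sequence of such solutions. Choose $x_j,y_j$ at which the expression is at least $H_j/2$, with $d(x_j)\leq d(y_j)$. Let $\lambda_j:=d(x_j)/H_j^2$ and
\begin{equation*}
w_j(z):=\lambda_j^{-1}\big(u_j(x_j+\lambda_jz)-u_j(x_j)\big),\qquad z_j:=\lambda_j^{-1}(y_j-x_j).
\end{equation*}
Then $[Dw_j]_{1/2}\leq\sqrt2$ in $B(0,H_j^2/2)$, and
\begin{equation}\label{eq:nontrivial}
|Dw_j(z_j)-Dw_j(0)|\geq\tfrac12|z_j|^{1/2}>0.
\end{equation}
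In particular $(z_j)$ is bounded. The components of $w_j$ solve uniformly elliptic equations with uniformly H\"older continuous coefficients and with right hand sides that tend to zero uniformly. By \eqref{eq:CZ}, a subsequence converges in $C^{1,3/4}_{loc}(\R^n)$, and weakly in $W^{2,p}_{loc}(\R^n)$ for every $p$, to a map $w$ with $\nu\leq\nu_0$ and $\LL w=0$. By Schauder theory $w$ is smooth. Its graph has zero mean curvature, and it is complete because $g\geq\nu_0^{-2}I$. By Theorem \ref{th:bernstein}, $w$ is affine. Hence $[Dw_j]_{1/2}\to0$ on bounded sets, which contradicts \eqref{eq:nontrivial}.
\end{proof}


\section{Proof of Theorems \ref{th:main}, \ref{th:singular} and \ref{th:dirichlet}}\label{section:proof}

We return to $n\geq3$ and $m=2$, and begin with smooth data.

\begin{theorem}\label{th:smooth}
Let $\rho\in C_c^\infty(\R^n;\R^2)$. Then the potential of $\rho$ is a smooth strictly spacelike solution of \eqref{eq:main}, and
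\begin{equation}\label{eq:global}
\nu\leq\exp\big(C(1+\Vert\rho\Vert_\infty^2)\big)\quad\text{in }\R^n,
\end{equation}
where $C$ depends only on $n$, $Z_0$ and an upper bound for $\Vert\rho\Vert_*$.
\end{theorem}

\begin{proof}
Let $\mathcal G:=(L^2\cap C^{0,1/2})(\R^n;\R^{2\times n})$. Consider the Banach space $\mathcal B:=\{v\in D_0^{1,2}:Dv\in\mathcal G\}$ with norm $\Vert Dv\Vert_{\mathcal G}$, and the Banach space $\mathcal B':=\{\div G:G\in\mathcal G\}$ with the quotient norm. We have $\rho\in\mathcal B'$, because the derivative of its Newtonian potential lies in $\mathcal G$. On the open set $\mathcal O:=\{v\in\mathcal B:\sup|P_0+Dv|_\op<1\}$ define
\begin{equation*}
T(v):=-\div\big(DF(P_0+Dv)-Z_0\big).
\end{equation*}
The function $F$ is smooth in $\{|P|_\op<1\}$, $DF(P_0)=Z_0$, and $C^{0,1/2}$ acts boundedly on $\mathcal G$ by multiplication. Hence $T:\mathcal O\to\mathcal B'$ is of class $C^1$, with
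\begin{equation*}
T'(v)w=-\div\big(D^2F(P_0+Dv)Dw\big).
\end{equation*}
By \eqref{eq:legendre} and the Lax--Milgram theorem, the equation $T'(v)w=\div G$ has a unique solution $w\in D_0^{1,2}$ for each $G\in\mathcal G$. Applying \eqref{eq:schauder} on all unit balls shows that $w\in\mathcal B$. So $T'(v)$ is an isomorphism.

Let $\mathcal S$ be the set of $s\in[0,1]$ for which $T(v)=s\rho$ has a solution $v_s\in\mathcal O$. It contains $0$, and it is open by the inverse function theorem. For $s\in\mathcal S$ the map $u_s:=P_0x+v_s$ is smooth. It is the potential of $s\rho$ by Lemma \ref{lm:duality}, so $\Vert Dv_s\Vert_2+\Vert v_s\Vert_\infty\leq M$ by Lemma \ref{lm:minimizer}. Put
\begin{equation*}
\theta:=\tfrac12(1-|P_0|_\op),\qquad R:=2M/\theta.
\end{equation*}
If $|x-x_0|=R$, then $|u_s(x)-u_s(x_0)|\leq(1-2\theta)R+2M=(1-\theta)R$. By Lemma \ref{lm:nondiv} and Theorem \ref{th:apriori}, $u_s$ satisfies \eqref{eq:global}. By Lemma \ref{lm:holder}, the maps $v_s$ are bounded in $\mathcal B$.

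If $s_j\in\mathcal S$ and $s_j\to s$, then a subsequence of $(v_{s_j})$ converges in $C^1_{loc}$ and weakly in $D_0^{1,2}$. The limit satisfies the same bounds, so it lies in $\mathcal O$, and it solves $T(v)=s\rho$. Hence $\mathcal S$ is closed, and $1\in\mathcal S$.
\end{proof}

Next we describe limits of smooth solutions. The first two steps of the proof replace the anti-peeling theorem \cite[Theorem 3.2]{BS}. They show that a leaf with more than one point has no extreme point in the region where the charge is locally bounded.

\begin{theorem}\label{th:limit}
Let $\Sigma\subset\R^n$ be closed. Let $u_j$ be smooth strictly spacelike solutions of \eqref{eq:main} in $\R^n$, whose charges $\rho_j$ are bounded in $L^\infty_{loc}(\R^n\setminus\Sigma)$ and converge to $\rho$ in the sense of distributions in $\R^n\setminus\Sigma$. Suppose that $u_j\to u$ locally uniformly and that $u-P_0x$ is bounded. Then $K:=K(u,\Sigma)$ is closed and contains all light segments of $u$. In $\R^n\setminus K$ the map $u$ is a strictly spacelike solution of \eqref{eq:main}, of class $W^{2,p}_{loc}$ for every $p<\infty$.
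\end{theorem}

\begin{proof}
Let $\sigma$ and $\sigma_j$ be associated with $u$ and $u_j$, and let $N_y:=\{x:\sigma(x,y)=0\}$. If $x\in N_y$, then
\begin{equation}\label{eq:length}
(1-|P_0|_\op)|x-y|\leq2\Vert u-P_0x\Vert_\infty.
\end{equation}
So the sets $N_y$ and the leaves of $u$ are compact, with uniformly bounded diameters. It follows that $K$ is closed.

\textit{Step 1.} We claim that for every $y\in\R^n$
\begin{equation}\label{eq:hull}
N_y\subset\conv\big(\{y\}\cup(N_y\cap\Sigma)\big).
\end{equation}
Suppose that $x^*\in N_y$ lies outside this compact convex set. Then some open ball contains the set, while $x^*$ lies outside its closure. In other words, there is a function $\ell(x)=|x-\bar x|^2-R^2$ with $\ell<0$ on $\{y\}\cup(N_y\cap\Sigma)$ and $\ell(x^*)>0$. The compact set $N_y\cap\{\ell\geq0\}$ has a bounded open neighbourhood $V$ with $\overline V\cap\Sigma=\emptyset$. Choose $\Lambda$ such that $|\rho_j|\leq\Lambda$ in $V$ for all $j$, and choose $k\geq8n$ with $k>2\Lambda^2\max_{\overline V}\ell$.

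The functions $\ell^k/\sigma_j(\cdot,y)$ are continuous on $\overline V\cap\{\ell\geq0\}$, since this set does not contain $y$. They vanish where $\ell=0$. They are uniformly bounded on $\partial V\cap\{\ell\geq0\}$, because $\sigma(\cdot,y)>0$ there. At $x^*$ they tend to infinity. So for large $j$ the maximum is attained at a point $x\in V\cap\{\ell>0\}$. Thus $e^{-\psi}\sigma_j(\cdot,y)$ has a positive local minimum at $x$, where $\psi:=k\log\ell$. We have
\begin{equation*}
D^2\psi+\tfrac12D\psi\otimes D\psi=\frac{2k}\ell I+\Big(\frac{k^2}2-k\Big)\frac{D\ell\otimes D\ell}{\ell^2}>4\Lambda^2I.
\end{equation*}
By the convexity of $\ell$, we also have $(x-y)\cdot D\psi(x)\geq k(\ell(x)-\ell(y))/\ell(x)\geq8n$. This contradicts Lemma \ref{lm:onepoint} and proves \eqref{eq:hull}.

\textit{Step 2.} Let $L$ be a leaf with more than one point, and let $y$ lie in its relative interior. By Lemma \ref{lm:leaves} and \eqref{eq:hull}, $L=\conv(\{y\}\cup(L\cap\Sigma))$. Since $y$ is not an extreme point of $L$, all extreme points of $L$ lie in $\Sigma$. By the theorems of Minkowski and Carath\'eodory, every point of $L$ is a convex combination of at most three of them. Hence $L\subset K$, and so $K$ contains every light segment.

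\textit{Step 3.} Let $x_0\notin K$, and choose $R>0$ with $\overline{B(x_0,2R)}\cap\Sigma=\emptyset$. By Step 2, $N_{x_0}=\{x_0\}$. So there is $\theta>0$ such that $|u-u(x_0)|\leq(1-2\theta)R$ on $\partial B(x_0,R)$. For large $j$ and all $x_1\in B(x_0,\theta R/4)$, it follows that $|u_j-u_j(x_1)|\leq(1-\theta)R$ on $\partial B(x_1,R)$. By Theorem \ref{th:apriori}, the functions $\nu_j$ are uniformly bounded in $B(x_0,\theta R/4)$. By Lemma \ref{lm:holder}, in a smaller ball $u_j\to u$ in $C^1$ and weakly in $W^{2,p}$ for every $p<\infty$. So $u$ is strictly spacelike there, and we can pass to the limit in the equation.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:singular}]
Let $\rho_j$ be as in Lemma \ref{lm:approx}. By that lemma and Theorem \ref{th:smooth}, the potentials $u_j$ of $\rho_j$ satisfy the assumptions of Theorem \ref{th:limit}. This proves the first part.

Now let $\rho=\sum a_i\delta_{x_i}$ and $v=u-P_0x$. From $I_\rho(v)\leq0$, \eqref{eq:growth} and \eqref{eq:sup} we get $\Vert v\Vert_\infty^{n-1}\leq C\sum|a_i|$. By \eqref{eq:length}, condition \eqref{eq:separated} with a suitable constant implies $K=\Sigma$. By Lemma \ref{lm:minimizer}, $Z:=DF(Du)$ has finite energy, and so it is locally integrable.

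If $w\in C_c^\infty(\R^n;\R^2)$ is constant near each $x_i$, then $v+sw\in\X$ for small $|s|$. Minimality gives $\int\langle Z,Dw\rangle\dx=\langle\rho,w\rangle$. For general $w\in C_c^\infty$ we apply this to
\begin{equation*}
w-\sum_{i=1}^N\big(w-w(x_i)\big)\chi\big(j(\cdot-x_i)\big).
\end{equation*}
For large $j$ these maps agree with $w$ on $\Sigma$, and their derivatives converge to $Dw$ boundedly almost everywhere. Hence $-\div Z=\rho$ in $\R^n$, and Lemma \ref{lm:duality} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
Part i) follows from Theorem \ref{th:singular} with $\Sigma=\emptyset$ and Schauder theory. By Lemma \ref{lm:minimizer}, $Z$ has finite energy. So ii) and iii) follow from Lemmas \ref{lm:duality} and \ref{lm:fenchel}. If $\rho$ is bounded, the approximations satisfy $\Vert\rho_j\Vert_\infty\leq\Vert\rho\Vert_\infty$ and $\Vert\rho_j\Vert_*\leq C\Vert\rho\Vert_*$. Then \eqref{eq:global} is a uniform bound on the Lipschitz constants of the $u_j$. It passes to the limit and gives iv).
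\end{proof}

\begin{remark}\label{rm:currents}
Let $\rho$ be bounded and admissible. By \eqref{eq:global} and Lemma \ref{lm:holder}, applied to the $u_j$, the minimizer $v$ lies in the set $\mathcal O$ of the proof of Theorem \ref{th:smooth}. The implicit function theorem applies at $(v,0)$ to $(w,G)\mapsto-\div(DF(P_0+Dw+G)-Z_0)$. For every sufficiently small $G\in\mathcal G$ it gives a H\"older continuous field with $-\div Z=\rho$ and $\curl DW(Z)=\curl G$. So the stationary equations can be solved with arbitrary bounded charges and with currents that are small in terms of the charges.
\end{remark}

\begin{proof}[Proof of Theorem \ref{th:dirichlet}]
We take $Z_0=0$ and extend $\rho$ by zero. Setting $\varphi=0$ outside a large ball and using Kirszbraun's theorem, we extend $\varphi$ to an element of $\X$. Let $\mu$ be a finite positive measure whose support is $\partial\Omega$. As in Lemma \ref{lm:minimizer}, the functional
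\begin{equation*}
I_\rho(w)+\frac j2\int|w-\varphi|^2\,d\mu
\end{equation*}
has a minimizer $v_j\in\X$. Comparison with $\varphi$ shows that $(v_j)$ is bounded in $D_0^{1,2}$ and that $\int|v_j-\varphi|^2d\mu\to0$. A subsequence converges weakly and locally uniformly to some $u\in\X$ with $u=\varphi$ on $\partial\Omega$. If $w\in\X$ and $w=\varphi$ on $\partial\Omega$, then $I_\rho(u)\leq\liminf I_\rho(v_j)\leq I_\rho(w)$. Any competitor in $\overline\Omega$, extended by $u$, is such a map $w$. Hence the restriction of $u$ to $\overline\Omega$ is a minimizer.

Since $I_\rho$ is convex and the penalty is differentiable, $v_j$ is the potential of the admissible charge $\rho+j(\varphi-v_j)\mu$. We approximate each $v_j$ by Lemma \ref{lm:approx} and take a diagonal sequence. This gives smooth solutions $u_j\to u$ whose charges, on each compact subset of $\R^n\setminus\partial\Omega$ and for large $j$, are mollifications of $\rho$ at scales tending to zero. Theorem \ref{th:limit} with $\Sigma=\partial\Omega$ gives the asserted regularity outside $K:=K(\varphi,\partial\Omega)$.

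Let $u'$ be another minimizer, extended by $u$. By Lemma \ref{lm:leaves}, both maps are affine on each of the convex hulls that make up $K$. So $u'=u$ on $K$, and $Du'=Du$ a.e. on $K$. In $\Omega\setminus K$ we have $|Du+Du'|_\op<2$ a.e., so $Du'=Du$ a.e. there by Lemma \ref{lm:convex}. Hence $u'=u$.
\end{proof}


\section{Proof of Theorem \ref{th:example} and optimality of the estimate}\label{section:examples}

Write $x=(x',x'')\in\R^2\times\R^{n-2}$, $s:=|x'|$ and $\omega:=x'/s$, and let $\omega^\perp$ be the rotation of $\omega$ by a right angle. We consider maps of the form
\begin{equation*}
u=(1-f)x'=U\omega,\qquad f=f(s,x''),\qquad U:=s(1-f).
\end{equation*}
Then $Du=\omega\otimes DU+(1-f)\,\omega^\perp\otimes\omega^\perp$. The matrix $\gamma(Du)$ has eigenvectors $\omega$ and $\omega^\perp$, with eigenvalues
\begin{equation*}
a:=1-|DU|^2\qquad\text{and}\qquad b:=f(2-f).
\end{equation*}
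Where these are positive, we put $q:=\sqrt{a/b}$. From $DF(Du)=\sqrt{\det\gamma}\,\gamma^{-1}Du$ we get
\begin{equation}\label{eq:exZ}
Z:=DF(Du)=\big(q^{-1}\omega\otimes\omega+q\,\omega^\perp\otimes\omega^\perp\big)Du,
\end{equation}
and therefore
\begin{equation}\label{eq:exdiv}
\div Z=\Big(\div\big(q^{-1}DU\big)-\frac{q(1-f)}s\Big)\omega.
\end{equation}

The next construction is in the spirit of the scalar examples in \cite{BIMM}.

\begin{proof}[Proof of Theorem \ref{th:example}]
Let $\xi(s):=\exp(-1/(s-\frac18))$ for $s>\frac18$ and $\xi(s):=0$ otherwise. In the ball $B(0,\frac14)$ we take
\begin{equation*}
f:=|x''|^2+\xi(s),\qquad u_0:=(1-f)x'.
\end{equation*}
The map $u_0$ is smooth, and it is an isometry on the disc $\Gamma:=\{s\leq\frac18,\ x''=0\}=\{f=0\}$. We have $0\leq f+s\xi'\leq1$ and
\begin{equation*}
a=(f+s\xi')(2-f-s\xi')-4s^2|x''|^2.
\end{equation*}
Consequently,
\begin{equation}\label{eq:ab}
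\tfrac34f+s\xi'\leq a\leq2(f+s\xi'),\qquad f\leq b\leq2f.
\end{equation}
So $u_0$ is strictly spacelike outside $\Gamma$, and $q^{-1}$ is bounded.

Let $\epsilon\in(0,1)$. We have $\xi'+|\xi''|\leq C_\epsilon\xi^{1-\epsilon}\leq C_\epsilon f^{1-\epsilon}$. The derivative along $DU$ is $U_s\partial_s-2s\,x''\cdot D_{x''}$. Hence
\begin{equation*}
|DU\cdot Da|+|DU\cdot Db|\leq C\big(f+\xi'+|\xi''|\big)\leq C_\epsilon f^{1-\epsilon}.
\end{equation*}
With \eqref{eq:ab} this gives $q+|DU\cdot D(q^{-1})|\leq C_\epsilon f^{-\epsilon}$. By \eqref{eq:exZ} and \eqref{eq:exdiv},
\begin{equation}\label{eq:exbound}
|Z|+|\div Z|\leq C_\epsilon|x''|^{-2\epsilon}
\end{equation}
where $s\geq\frac1{16}$ and $x''\neq0$. For $s<\frac18$ we have $q^2=1-4s^2/(2-|x''|^2)$. There $(q^{-1}-q)/s^2$ is smooth, so $Z=(qI+(q^{-1}-q)\omega\otimes\omega)Du_0$ extends smoothly. Thus \eqref{eq:exbound} holds wherever $x''\neq0$.

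Choose a smooth compactly supported function $\lambda:[0,\infty)\to[0,\frac14)$ with $\lambda(t)=t$ for $t\leq\frac15$ and $|\lambda'(t)|<1$ for $t>\frac15$. Let $\pi(x):=\lambda(|x|)x/|x|$ and $u:=u_0\circ\pi$. Then $u=u_0$ in $B(0,\frac15)$, and $|D\pi|_\op<1$ for $|x|>\frac15$. So $u\in C_c^\infty\cap\X$, and $u$ is strictly spacelike outside $\Gamma$. Define $Z:=DF(Du)$ and $\rho:=-\div Z$ pointwise outside $\Gamma$. Both have compact support. By \eqref{eq:exbound}, both lie in $L^p$ for every $p<\infty$.

The equation $-\div Z=\rho$ also holds across $\Gamma$ in the sense of distributions. To see this, multiply a test function supported in $B(0,\frac15)$ by a cut-off in $x''$ that vanishes for $|x''|\leq\delta$ and equals one for $|x''|\geq2\delta$. The last $n-2$ columns of $Z$ are $-2sq^{-1}\omega\otimes x''=O(|x''|)$. So the term containing the derivative of the cut-off is $O(\delta^{n-2})$, and it vanishes in the limit.

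By Lemma \ref{lm:duality}, $u$ is the potential of $\rho$, and $Z$ is the unique minimizer of $\mathcal E$. Finally, on $\{x''=0\}$ the bounds \eqref{eq:ab} give $q^2\geq s\xi'/(2\xi)\to\infty$ as $s\downarrow\frac18$. Since $|Z|\geq q(1-f)$ there and $Z$ is continuous outside $\Gamma$, the field $Z$ is not essentially bounded near the edge of the disc.
\end{proof}

We finish by showing that $\Lambda^2R^2$ in Theorem \ref{th:apriori} cannot be replaced by a smaller power of $\Lambda R$, even for solutions of \eqref{eq:main} with $m=2$.

\begin{theorem}\label{th:sharp}
For every $\lambda\geq1$ there is a smooth strictly spacelike solution of \eqref{eq:main} in $\overline{B(0,1)}$ such that
\begin{equation*}
|\rho|\leq C\lambda,\qquad|u-u(0)|\leq1-\frac1{6\lambda^2},\qquad\nu(0)\geq e^{\lambda^2/2},
\end{equation*}
where $C$ is an absolute constant.
\end{theorem}

\begin{proof}
Take $f:=(6\lambda^2)^{-1}\exp(\lambda^2(s^2-1))$ and put $w:=1+2\lambda^2s^2$. For $s\leq1$ we have $U'=1-fw$ and $0<f\leq fw\leq\frac12$. So $u=(1-f)x'$ is smooth and strictly spacelike, and $|u|\leq U(1)=1-(6\lambda^2)^{-1}$. Also $\nu(0)^{-2}\leq2f(0)\leq e^{-\lambda^2}$. Moreover,
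\begin{equation*}
q^2=w\,\frac{2-fw}{2-f}=1+(w-1)\frac{2-f(w+1)}{2-f},
\end{equation*}
and the last fraction lies in $[\frac12,1]$. Hence $q\geq\lambda s$ and $0\leq q^2-1\leq2\lambda^2s^2$. The derivatives of $f$, $w$ and $fw$ are bounded by $C\lambda^2s$, and therefore so are $U''$ and $q'/q$. By \eqref{eq:exdiv},
\begin{equation*}
|\div Z|=\Big|\Big(\frac{U'}q\Big)'-\frac{f(w-1)+(1-f)(q^2-1)}{sq}\Big|\leq\frac{C\lambda^2s}q\leq C\lambda.\qedhere
\end{equation*}
\end{proof}


\end{document}
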